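\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks
\let\pa=\partial
\let\na=\nabla
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cS}{\mathcal S}
\newcommand{\cH}{\mathcal H}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\bv}{\mathbf v}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[Secondary instability of the 3D Couette flow]{Secondary instability of the three-dimensional Couette flow at the threshold amplitude}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the unforced Navier--Stokes equations near the Couette flow on $\T\times\R\times\T$. Perturbations smaller than a fixed multiple of the viscosity $\nu$ are known to lose their streamwise dependence. For every small $\nu$, we construct an analytic perturbation of size $C\nu$ whose streamwise dependent part starts below $e^{-c/\nu}$ and grows to a size independent of $\nu$. Thus a streak created by the lift-up effect can break down, and the smallest amplitude that causes breakdown is comparable to $\nu$.
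\end{abstract}

\maketitle

\section{Introduction}
Let $(y,0,0)+u$ solve the incompressible Navier--Stokes equations with viscosity $\nu>0$ on $\T\times\R\times\T$, where $\T=\R/2\pi\mathbb Z$. The perturbation $u=(u_1,u_2,u_3)$ of the Couette flow satisfies
\begin{equation}\label{eq-NS}
\left\{\begin{array}{l}
\pa_tu+y\pa_xu+(u_2,0,0)+u\cdot\na u+\na p-\nu\Delta u=0,\\
\na\cdot u=0,\qquad u(0,x,y,z)=u_{in}(x,y,z).
\end{array}\right.
\end{equation}
We write $u_{\neq}$ for $u$ minus its average in $x$.

The solutions $\bar u$ of \eqref{eq-NS} that do not depend on $x$ are called streaks. With $\bar u_\perp=(\bar u_2,\bar u_3)$ and $\na_\perp=(\pa_y,\pa_z)$, they solve
\begin{equation}\label{eq-streak}
\left\{\begin{array}{l}
\pa_t\bar u_\perp+\bar u_\perp\cdot\na_\perp\bar u_\perp+\na_\perp p-\nu\Delta\bar u_\perp=0,\qquad\na_\perp\cdot\bar u_\perp=0,\\
\pa_t\bar u_1+\bar u_\perp\cdot\na_\perp\bar u_1-\nu\Delta\bar u_1=-\bar u_2.
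\end{array}\right.
\end{equation}
The field $\bar u_\perp$ is called the roll. A roll of size $\nu$ produces a component $\bar u_1$ of order one in a time $\nu^{-1}$. This is the lift-up effect \cite{EP}.

The Couette flow is linearly stable for every $\nu$, but in experiments it undergoes transition. Trefethen, Trefethen, Reddy and Driscoll \cite{TTRD} asked how the smallest amplitude that triggers transition scales with $\nu$. The expected route is that rolls create a streak, and the streak then breaks down through a secondary instability of the $x$-dependent modes. Computations and formal asymptotics place the threshold of this route at amplitude $\nu$; see Waleffe \cite{Wal}, Reddy--Schmid--Baggett--Henningson \cite{RSBH}, Chapman \cite{Cha}, and the survey \cite{BGMs}.

The stability half of this prediction has been proved. Bedrossian--Germain--Masmoudi obtained stability for Gevrey data of size $c\nu$ \cite{BGM1} and for Sobolev data of size $c\nu^{3/2}$ \cite{BGM3}. Wei--Zhang \cite[Theorem 1.1 and Proposition 2.1]{WZ} showed that there is a constant $C$ such that, for $\nu\in(0,1)$ and $\|u_{in}\|_{H^2}\le\nu/C$, the solution is global and
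\begin{equation}\label{eq-WZ}
\|u_2(t)\|_{H^2}\le C\|u_{in}\|_{H^2},\qquad
\|u_{\neq}(t)\|_{L^2}\le C\nu^{-1}e^{-\nu^{1/3}t/C}\|u_{in}\|_{H^2}.
\end{equation}
(Their period is $1$, and a rescaling gives the period $2\pi$.) Stability at the same scale holds in a channel \cite{CWZ} and, under a low frequency condition, on $\T\times\R^2$ \cite{CYY}.

Much less is known about the instability half. The lift-up effect shows that $u_1$ need not stay small above the scale $\nu$. This is not yet transition: a streak is smooth for all time, its roll never gains energy, and $u_{\neq}\equiv0$. In \cite{BGM2}, Gevrey data of size $\epsilon\le\nu^{2/3+}$ are followed up to the time $c\epsilon^{-1}$, and the solution is shown to approach a growing streak. As the authors point out, their analysis stops before the secondary instability.

One obstacle is already visible in two dimensions. A monotone shear flow is nonlinearly stable if it remains spectrally stable under the heat flow \cite{LZ1}. Li--Zhao \cite{LZ2} found a flow that is initially stable and that viscosity makes spectrally unstable at a time of order $\nu^{-1}$; the neutral state in between is studied in \cite{LRWZ}. They compared this with the secondary instability of streaks. They also observed that nonlinear growth follows if a small force supplies a disturbance after the flow has become unstable, and they left the unforced problem open. Without a force, the disturbance has to survive the stable period. For the Couette flow itself the $x$-dependent modes decay like $e^{-c\nu t^3}$, which is $e^{-c/\nu^2}$ at $t=\nu^{-1}$. An instability that lasts for a time $\nu^{-1}$ gives back only $e^{C/\nu}$. An unstable streak is therefore not enough to prove breakdown. One also needs a lower bound on what enhanced dissipation leaves in the unstable direction.

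In this paper we prove such a lower bound, and we use it to establish breakdown at the amplitude $\nu$.

\subsection{Main results}
For a small constant $\gamma>0$ and a positive integer $n$, define the divergence free roll
\begin{equation}\label{eq-roll}
R_n=\Big(0,\ \gamma^{\frac32}n^2g\big(\tfrac y\gamma\big)\cos nz,\ -\gamma^{\frac12}n\,g'\big(\tfrac y\gamma\big)\sin nz\Big),
\end{equation}
where
\[
g(Y)=\Big(\frac{256\sqrt2}{3\pi}\Big)^{\frac12}\frac{Y}{1+Y^2}.
\]
We measure the data in the analytic norm $\|f\|_{\cG}=\|e^{\gamma|\na|/2}f\|_{L^2}$, which is finite for $R_n$. We write $f=\sum_{k,l}f^{k,l}(y)e^{ikx+ilz}$.

\begin{theorem}\label{thm}
There exist $\gamma>0$ and $n_0$ such that, for each multiple $n\ge n_0$ of $4$, there are constants $c,\nu_0>0$ with the following property. For every $0<\nu\le\nu_0$ there exist a real divergence free field $u_{in}$ and a time $T_*\in[c\nu^{-1},\nu^{-1}]$ such that:
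\begin{itemize}
\item the datum is close to a roll of size $\nu$, and its $x$-dependent part is exponentially small:
\[
\|u_{in}-\nu R_n\|_{\cG}\le\nu e^{-n/2},\qquad\|(u_{in})_{\neq}\|_{\cG}\le e^{-c/\nu};
\]
\item the solution of \eqref{eq-NS} is smooth on $[0,T_*]$, and $\|u_{\neq}(t)\|_{H^3}\le e^{-\gamma(T_*-t)/2}$ on this interval;
\item at $t=T_*$, both oblique modes $(k,l)=(1,\pm1)$ of the normal velocity are of order one:
\[
\|u_2^{1,\pm1}(T_*)\|_{L^2(\R)}\ge c,\qquad\|u_2^{1,\pm1}(T_*)\|_{L^\infty(\R)}\ge c.
\]
\end{itemize}
\end{theorem}

The domain is fixed, there is no force, and every small viscosity is covered. We are not aware of an earlier proof that a solution starting near the three-dimensional Couette flow passes through the secondary instability.

\begin{remark}[Three-dimensionality]
If a flow is invariant under translations in some direction of the $(x,z)$-plane, its frequencies $(k,l)$ lie on a line through the origin. No such line contains both $(1,1)$ and $(1,-1)$. Hence $u(T_*)$ is at $L^2$ distance at least $c$ from all these flows, and in particular from all streaks and all two-dimensional flows.
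\end{remark}

\begin{remark}[Role of viscosity]
As in \cite{LZ2}, the instability is driven by viscosity and involves no boundary. Without diffusion the roll would only rearrange the streamwise velocity. Diffusion in $z$ turns the streak into a new shear flow, and the growing waves come from the inflection points of this spanwise averaged profile. They are not the sinuous modes of a strongly $z$-dependent streak that are computed in \cite{RSBH}.
\end{remark}

\begin{remark}[What is not proved]
The constant $c$ is small, and we make no claim about the solution after $T_*$. The correction to $\nu R_n$ depends on $\nu$ and is selected by a maximum principle. We do not prove that breakdown is generic, as suggested in \cite{BGM2}.
\end{remark}

Together with \eqref{eq-WZ}, Theorem \ref{thm} determines the threshold up to a constant. For a norm $X$ and a number $c_*>0$, let $\mathcal A_X(\nu)$ be the infimum of $\|u_{in}\|_X$ over all data whose strong solution satisfies $\|u_{\neq}(t)\|_{L^2}\ge c_*$ at some time.

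\begin{theorem}\label{thm2}
Let $c_*>0$ be sufficiently small. Let $X$ be a Sobolev norm $H^\sigma$ with $\sigma\ge2$, a Gevrey norm $\|e^{\rho|\na|^s}\cdot\|_{L^2}$ with $\rho>0$ and $0<s<1$, or the analytic norm $\cG$. There is a constant $C=C(X,c_*)$ such that, for all small $\nu$,
\[
C^{-1}\nu\le\mathcal A_X(\nu)\le C\nu.
\]
\end{theorem}

\subsection{Main ideas}
We steer the streak to the shear flow
\begin{equation}\label{eq-back}
b_*(y)=y+\gamma^2\Theta_*(y/\gamma),\qquad\Theta_*=\tfrac18(g^2)'.
\end{equation}
The roll $\nu R_n$ lives for a time $(\nu n^2)^{-1}$. During this time it acts on the mean flow as an additional diffusivity proportional to $g^2$, as in Taylor dispersion \cite{Tay}, and it leaves behind a profile close to $b_*$. The normalization \eqref{eq-roll} makes this outcome independent of $n$. That a thin defect of the form \eqref{eq-back} can destabilize the Couette flow goes back to Gill \cite{Gil}; see \cite{BDY} for the reduced dynamics and \cite{LinZ,LMZ,LZ2} for rigorous results. With our choice of $g$, the waves $(1,\pm1)$ grow at a rate close to $\gamma$ up to the time $\gamma^3\nu^{-1}$. These facts are proved in Section \ref{sec-2}.

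The main step, in Section \ref{sec-3}, is to show that a disturbance survives until this growth starts. We do not track it through the stable period. We use instead that a superposition $\nu\sum_rA_rR_r$ leads to nearly the same profile $b_*$ whenever $\sum_rA_r^2=1$, even for complex $A_r$. The amplitude passed to the growing mode is then a holomorphic function on this quadric. If only frequencies $r\ge m$ are present, the function is bounded by $\exp(C\nu^{-1}m^{-3/2})$.

We begin with the flow $b_*$ itself, regarded as the effect of a very fast roll. It is far too large a perturbation, but it has no stable period, so nothing is lost. We then move the weight from the frequency $2m$ to the frequency $m$ along a complex curve in the quadric, and repeat. By the three circles theorem, each move multiplies the logarithm of the loss by at most $\frac52$ and adds $C\nu^{-1}m^{-3/2}$. Since $\frac52<2^{3/2}$, these losses form a convergent geometric series. At the end we have a real datum of size $C\nu$, and for large $n$ the total loss is much smaller than the later growth. The use of a complex parameter to bound growth from below is due to Herman \cite{Her} and Sorets--Spencer \cite{SS}, in the setting of Lyapunov exponents.

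In Section \ref{sec-4} we pass to the nonlinear equation by the high order expansion of Grenier \cite{Gre}, carried out over the whole time interval of length $\nu^{-1}$.

\medskip
\noindent{\bf Notations}: The letter $C$ stands for constants that never depend on $\nu$. In Section \ref{sec-2} they are absolute unless a subscript shows otherwise. In Section \ref{sec-3} they may depend on $\gamma$, and in Section \ref{sec-4} and the appendix also on $n$. We normalize the Fourier transform by $f(Y)=\int\hat f(\xi)e^{i\xi Y}d\xi$, so that $\widehat{f_1f_2}=\hat f_1*\hat f_2$. We set
\[
\langle\xi\rangle=(1+\xi^2)^{\frac12},\qquad\|f\|_{\mathcal F}=\|\langle\xi\rangle^2\hat f\|_{L^1\cap L^2},\qquad f_1\star f_2(s)=\int_0^sf_1(s-s')f_2(s')ds'.
\]
The mirror image of a vector field $w$ is $(\mathcal Rw)(x,y,z)=(w_1,w_2,-w_3)(x,y,-z)$.

\section{Stability transition of the streak}\label{sec-2}
In this section we construct a family of streaks that relax to a neighborhood of $b_*$, and we describe the linearized flow in this neighborhood.

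Let $n\ge\gamma^{-2}$ be a multiple of $4$ and let $\nu\le(2n)^{-4}$. Let $N$ be the largest number of the form $2^in$ with $N\le\nu^{-1/4}$. We call the numbers $m\in\{n,2n,4n,\dots,N\}$ levels. To a complex vector $A=(A_m,A_{2m},\dots,A_N)$ we associate the datum
\begin{equation}\label{eq-data}
\bar u^A(0)=A_N^2\big(\gamma^2\Theta_*(y/\gamma),0,0\big)+\nu\sum_{m\le r<N}A_rR_r.
\end{equation}
Here and below $r$ runs over levels. We say that $A$ is \emph{admissible at level $m$} if
\[
|A|_m:=\sum_{m\le r\le N}(r/m)^3|A_r|<2^{15}\qquad\text{and}\qquad\sum_{m\le r\le N}A_r^2=1.
\]
We decompose the total velocity $U=(y,0,0)+\bar u$ as
\begin{equation}\label{eq-form}
U=(b+\tilde U,\,U_\perp),\qquad b(t,y)=y+\gamma^2\Theta(t,y/\gamma),\qquad\int_\T\tilde U\,dz=0.
\end{equation}

\begin{proposition}\label{prop-streak}
There is an absolute constant $C_0$ such that the following holds for all small $\gamma$. If $|A|_m<2^{15}$, the system \eqref{eq-streak} has a global solution $\bar u^A$ with datum \eqref{eq-data}. It is mirror symmetric, $2\pi/m$-periodic in $z$, and holomorphic in $A$ with values in $L^\infty_tW^{1,\infty}$. For real $A$ it is the usual smooth solution. For $m<N$, changing the sign of $A_m$ translates it by $\pi/m$ in $z$. For $t\ge0$ we have $\|\Theta\|_{\mathcal F}\le C_0$ and
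\begin{equation}\label{eq-decay}
\|\tilde U\|_{L^\infty}+\frac{\|\na\tilde U\|_{L^\infty}}m+\frac{\|U_\perp\|_{L^\infty}}{\nu m^2}+\frac{\|\na U_\perp\|_{L^\infty}}{\nu m^3}\le C_0e^{-\nu m^2t/2}.
\end{equation}
If $A$ is admissible at level $m$, then
\begin{equation}\label{eq-close}
\|\Theta(t)-\Theta_*\|_{\mathcal F}\le C_0\gamma^{\frac12}
\end{equation}
for $m^{-3/2}\le\nu t\le\gamma^3$. If moreover $m=N$, then $\tilde U=0$, $U_\perp=0$, and \eqref{eq-close} holds for $0\le\nu t\le\gamma^3$.
\end{proposition}

Now let $U$ be any complex, $x$-independent, divergence free field of the form \eqref{eq-form} that is $\pi/2$-periodic in $z$, with $U-(y,0,0)\in L^\infty_tW^{1,\infty}$. We denote by $\cS_U(t,t')$ the solution operator of
\begin{equation}\label{eq-lin}
\pa_tw+U\cdot\na w+w\cdot\na U+\na p-\nu\Delta w=0,\qquad\na\cdot w=0.
\end{equation}
Let $\cH_k$ be the space of complex divergence free $L^2$ fields with $x$-frequency $k$ and $z$-frequencies $l\equiv k$ mod $2$. We split $\cH_1=\cH_+\oplus\cH_-$ according to $l\equiv\pm1$ mod $4$, so that $\cH_-=\mathcal R\cH_+$. All these spaces are invariant under $\cS_U$.

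On each of them, $\cS_U$ is given by the Duhamel series around the Couette flow. The series converges because, on bounded time intervals, the explicit Couette propagator maps $L^2$ to $H^1$ with norm $O_\nu((t-t')^{-1/2})$. In particular, $\cS_U$ is holomorphic in $U$.

\begin{proposition}\label{prop-step}
There are absolute constants $\beta\in(0,\frac1{10})$ and $C_*\ge1$ with the following property. Let $S\ge1$ and let $\gamma$ be small in terms of $S$. Then there exist, depending only on $S$ and $\gamma$:
\begin{itemize}
\item a number $\delta>0$, and a norm $\tn\cdot$ on the spaces $\cH_k$, $k\ge1$, which is equivalent to the $L^2$ norm uniformly in $k$;
\item a field $\phi\in\cH_+$ with the single frequency $(1,1)$, such that $\|\phi\|_{\cG}<\infty$ and $\tn\phi\le C_*$;
\item a functional $\Lambda(w)=\int_\R w_2^{1,1}\varphi\,dy$ with $\varphi\in L^2(\R)$, such that $\Lambda(\phi)=1$ and $\tn\Lambda\le C_*$.
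\end{itemize}
Suppose that $\nu\le\gamma^4$, and that on an interval $[t_0,t_0+\frac S{k\gamma}]$ the field $U$ satisfies \eqref{eq-close} and
\begin{equation}\label{eq-small}
\|\tilde U\|_{W^{1,\infty}}+\nu^{-1}\|U_\perp\|_{W^{1,\infty}}\le\delta.
\end{equation}
Then $\cS=\cS_U(t_0+\frac S{k\gamma},t_0)$ satisfies
\begin{align}
\tn{\cS w-e^S\Lambda(w)\phi}&\le C_*e^{(1-4\beta)S}\tn w&&\text{for }k=1,\ w\in\cH_+,\label{eq-step1}\\
\tn{\cS w}&\le C_*e^{(1-4\beta)S}\tn w&&\text{for }k\ge2,\ w\in\cH_k.\label{eq-step2}
\end{align}
\end{proposition}

\subsection{Proof of Proposition \ref{prop-streak}}
Set $\tau=\nu m^2t$, $Y=y/\gamma$, $Z=mz$ and $\varepsilon=(\gamma m)^{-1}\le\gamma$, and write
\[
\bar u=(\gamma\theta,\ \nu m^2\gamma v_2,\ \nu mv_3),\qquad\bv=(v_2,\varepsilon v_3).
\]
Then $U_\perp=\nu m^2\gamma\bv$. With $\Delta_\varepsilon=\varepsilon^2\pa_Y^2+\pa_Z^2$ and $\cT_\bv=v_2\pa_Y+v_3\pa_Z$, the system \eqref{eq-streak} becomes
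\[
\pa_\tau\bv-\Delta_\varepsilon\bv=-\mathbb P\cT_\bv\bv,\qquad\pa_Yv_2+\pa_Zv_3=0,\qquad\pa_\tau\theta-\Delta_\varepsilon\theta=-v_2-\cT_\bv\theta.
\]
At the frequency $(\xi,j)$ dual to $(Y,Z)$, $\mathbb P$ is the orthogonal projection onto $(\varepsilon\xi,j)^\perp$. The data are
\[
v_2(0)=\gamma^{\frac12}g(Y)\sum_{m\le r<N}A_r(r/m)^2\cos(rZ/m),\qquad\theta(0)=\gamma A_N^2\Theta_*(Y).
\]
Note that $|\hat g|$ is a constant multiple of $e^{-|\xi|}$.

\smallskip
\noindent\emph{Step 1. Norms.} The diffusion in $Y$ degenerates as $\varepsilon\to0$. We therefore use analytic norms with a shrinking radius, as is usual for hydrostatic limits (see for instance \cite{PZZ}). Let $\rho(\tau)=\frac14(1+e^{-\tau/4})$ and
\[
|f|_\alpha=\sum_{j\in\mathbb Z}\Big\|\sup_{\tau\ge0}e^{\alpha\tau+\rho(\tau)|\xi|}|\hat f(\tau,\xi,j)|\Big\|_{L^1_\xi\cap L^2_\xi},\qquad\|f\|_\alpha=|f|_\alpha+|\pa_Yf|_\alpha+|\pa_Zf|_\alpha.
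\]
Young's inequality gives $|f_1f_2|_{\alpha_1+\alpha_2}\le|f_1|_{\alpha_1}|f_2|_{\alpha_2}$. Let $Df=\int_0^\tau e^{(\tau-\tau')\Delta_\varepsilon}f(\tau')d\tau'$. We claim that
\begin{equation}\label{eq-D}
\|Df\|_\alpha\le C|f|_{\alpha+\frac14}
\end{equation}
if $\alpha=0$, and also if $0\le\alpha\le\frac34$ and $f$ has zero mean in $Z$. In both cases $j^2-\alpha\ge j^2/4$ on the support of $\hat f$. Since $e^{-\tau/4}=-16\rho'(\tau)$, we have
\[
\int_0^\tau e^{-(j^2-\alpha)(\tau-\tau')}e^{-(\rho(\tau')-\rho(\tau))|\xi|}e^{-\tau'/4}d\tau'\le\min\Big\{4,\frac{16}{|\xi|},\frac4{j^2}\Big\},
\]
which proves \eqref{eq-D}.

\smallskip
\noindent\emph{Step 2. Existence.} We work with fields $\bv$ that have zero mean in $Z$, satisfy $\pa_Yv_2+\pa_Zv_3=0$, and have $v_2$ even and $v_3$ odd in $Z$. The map $\bv\mapsto\mathbb P\cT_\bv\bv$ preserves this class. Indeed, at $j=0$ the projection keeps only the second component, which is odd and so has zero mean. In this class $|\hat v_3|\le|\xi||\hat v_2|$, and therefore
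\begin{equation}\label{eq-T}
|\cT_\bv f|_{\frac34+\alpha}\le2\|\bv\|_{\frac34}\|f\|_\alpha.
\end{equation}
The linear solution $\bv^L=e^{\tau\Delta_\varepsilon}\bv(0)$ satisfies $\|\bv^L\|_{3/4}\le C\gamma^{1/2}$, because $|A|_m<2^{15}$. Also $\|e^{\tau\Delta_\varepsilon}\theta(0)\|_0\le C\gamma$. For small $\gamma$, \eqref{eq-D} and \eqref{eq-T} allow us to solve
\[
\bv=\bv^L-D\mathbb P\cT_\bv\bv,\qquad\theta=e^{\tau\Delta_\varepsilon}\theta(0)-Dv_2-D\cT_\bv\theta
\]
one after the other by contraction. We obtain
\[
\|\bv-\bv^L\|_{\frac34}\le C\gamma,\qquad\|\bv\|_{\frac34}+\|\theta\|_0\le C\gamma^{\frac12}.
\]
The iterates are polynomials in $A$ and converge uniformly, so the solution is holomorphic in $A$. The symmetry statements hold for each iterate. For real $A$ the solution is real and bounded in $H^1\cap W^{1,\infty}$, so by uniqueness it is the smooth solution of \eqref{eq-streak}.

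\smallskip
\noindent\emph{Step 3. The mean profile.} Write $\theta=\gamma\Theta+\tilde\theta$, where $\gamma\Theta$ is the mean in $Z$. Then $\tilde U=\gamma\tilde\theta$. Since $Dv_2^L=\tau v_2^L$, the estimates \eqref{eq-D} and \eqref{eq-T} give
\[
\|\tilde\theta+\tau v_2^L\|_{\frac12}\le C\gamma,\qquad\|\tilde\theta\|_{\frac12}\le C\gamma^{\frac12}.
\]
In the original variables, this and the bound for $\bv$ yield \eqref{eq-decay}.

The mean of $\cT_\bv\theta$ equals the mean of $\pa_Y(v_2\tilde\theta)$, and
\[
|\pa_Y(v_2\tilde\theta)|_{\frac54}\le C\gamma,\qquad\big|\pa_Y\big(v_2\tilde\theta+\tau(v_2^L)^2\big)\big|_{\frac54}\le C\gamma^{\frac32}.
\]
As $\rho\ge\frac14$, the first bound gives $\|\Theta(\tau)\|_{\mathcal F}\le C\|\Theta\|_0\le C$. Put $H_\tau=e^{\tau\varepsilon^2\pa_Y^2}$ and $j_r=r/m$. The second bound and the orthogonality of the cosines give
\begin{align*}
\Theta(\tau)={}&A_N^2H_\tau\Theta_*+\sum_{m\le r<N}A_r^2\int_0^\tau4j_r^4\tau'e^{-2j_r^2\tau'}H_{\tau-\tau'}\Big[\tfrac18\pa_Y(H_{\tau'}g)^2\Big]d\tau'+O(\gamma^{\frac12})
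\end{align*}
in the norm $\mathcal F$. Replacing all the heat operators by the identity costs $C\varepsilon^2\tau=C\nu t\gamma^{-2}$. The weight $4j_r^4\tau'e^{-2j_r^2\tau'}$ has integral $1$ over $(0,\infty)$, and integral at most $2e^{-\tau}$ over $(\tau,\infty)$. If $\sum A_r^2=1$, we conclude that
\[
\|\Theta-\Theta_*\|_{\mathcal F}\le C\big(\gamma^{\frac12}+\nu t\gamma^{-2}+e^{-\tau}\big).
\]
For $\nu t\ge m^{-3/2}$ we have $\tau\ge m^{1/2}\ge\gamma^{-1}$, and \eqref{eq-close} follows. If $m=N$, there is no roll and $\Theta=H_\tau\Theta_*$. This completes the proof. \qed

\subsection{The limiting Volterra equation}
The Fourier transform of $Y^2(1+Y^2)^{-2}$ is $\frac14(1-|\xi|)e^{-|\xi|}$. Hence
\[
\Sigma_*(\xi):=-i\pi\widehat{\Theta_*''}(\xi)=\frac{8\sqrt2}3\xi^3(|\xi|-1)e^{-|\xi|},
\]
and
\[
K(\lambda):=\frac1{\sqrt2}\int_0^\infty e^{-\lambda s}\Sigma_*(s)ds=\frac{16(3-\lambda)}{(1+\lambda)^5}.
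\]
In particular $K(1)=1$ and $K'(1)=-3$.

Put $\kappa=(k^2+l^2)^{1/2}$. For the frequencies in $\cH_k$, $k\ge1$, we have either $\kappa=\sqrt2$ or $\kappa\ge2$. Let $\mathbf 1_\kappa$ equal $1$ in the first case and $0$ in the second. Let $\Gamma_\kappa$ be the resolvent kernel, defined on $s\ge0$ by $\Gamma_\kappa=\kappa^{-1}\Sigma_*+\kappa^{-1}\Sigma_*\star\Gamma_\kappa$.

\begin{lemma}\label{lem-kernel}
There is $\beta\in(0,\frac1{10})$ such that $|\Gamma_\kappa(s)-\frac13e^s\mathbf 1_\kappa|\le Ce^{(1-5\beta)s}$ for $s\ge0$, uniformly in $\kappa$.
\end{lemma}
\begin{proof}
The Laplace transform of $\Gamma_\kappa$ is $K_\kappa/(1-K_\kappa)$, where $K_\kappa=\sqrt2K/\kappa$. For $\operatorname{Re}\lambda\ge1$ we have $|3-\lambda|\le|1+\lambda|$ and $|1+\lambda|\ge2$. Thus $|K|\le1$ in this half plane, with equality only at $\lambda=1$.

For $\kappa=\sqrt2$, the rational function $K/(1-K)$ therefore has a simple pole at $1$ with residue $\frac13$, and its other poles have real part less than $1$. The estimate follows from partial fractions. For $\kappa\ge2$ and small $\beta$, we have $|K_\kappa|\le\min\{\frac9{10},C|1+\lambda|^{-4}\}$ on $\operatorname{Re}\lambda\ge1-5\beta$. The estimate follows by inverting the transform on the boundary of this half plane.
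\end{proof}

The growing mode and the functional that detects it are
\begin{equation}\label{eq-mode}
h_*(\xi)=\frac1{\sqrt2}\int_0^\infty e^{-s}\Sigma_*(\xi+s)ds,\qquad\Lambda_*(h)=\frac13\int_0^\infty e^{-\xi}h(\xi)d\xi.
\end{equation}
They satisfy $|h_*(\xi)|\le C\langle\xi\rangle^5e^{-|\xi|}$ and $\Lambda_*(h_*)=-\frac13K'(1)=1$.

\subsection{The Orr--Sommerfeld equation}
Let $U=(b,0,0)$ and fix a frequency $(k,l)$ with $k\ge1$. We drop the superscript $k,l$ and set $q=(\pa_y^2-\kappa^2)w_2$ and $\omega=ilw_1-ikw_3$. Then \eqref{eq-lin} is equivalent to the Orr--Sommerfeld and Squire equations
\begin{align}
\pa_tq+ikbq-ikb''w_2&=\nu(\pa_y^2-\kappa^2)q,\label{eq-OS}\\
\pa_t\omega+ikb\omega+ilb'w_2&=\nu(\pa_y^2-\kappa^2)\omega.\label{eq-Sq}
\end{align}
Put $s=k\gamma(t-t_0)$, write $q(t,\gamma Y)=\int h(s,\xi)e^{i\xi Y}d\xi$, and let
\[
d=\gamma\kappa,\qquad\mu=\frac\nu{k\gamma^3},\qquad P(\xi)=\frac d{\pi(d^2+\xi^2)},\qquad\Sigma=-i\pi\widehat{\Theta''}.
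\]
Equation \eqref{eq-OS} becomes
\begin{equation}\label{eq-h}
\pa_sh-\pa_\xi h+\mu(d^2+\xi^2)h=f,\qquad f:=\kappa^{-1}\Sigma*(Ph)-i\gamma\hat\Theta*h.
\end{equation}
In the rest of this section we use the norm $\|h\|_\kappa=\|\langle\xi/\kappa\rangle^{-1}h\|_{L^2}$.

\begin{lemma}\label{lem-OS}
Let $S\ge1$, let $\gamma$ be small in terms of $S$, and let $\nu\le\gamma^4$. Suppose that \eqref{eq-close} holds for $0\le s\le S$. Then the solution of \eqref{eq-h} with datum $h_0$ satisfies $\sup_{[0,S]}\|h\|_\kappa\le C_S\|h_0\|_\kappa$ and
\[
\|h(S)-\mathbf 1_\kappa e^S\Lambda_*(h_0)h_*\|_\kappa\le Ce^{(1-4\beta)S}\|h_0\|_\kappa,
\]
uniformly in $k,l,\nu$.
\end{lemma}
\begin{proof}
Let $\|h_0\|_\kappa=1$. We will use $\mu\le\gamma$, $\int P=1$, the inequality $\langle(\xi+\xi')/\kappa\rangle\le(1+|\xi'|)\langle\xi/\kappa\rangle$, and
\begin{equation}\label{eq-P}
\kappa^{-1}\|\xi P\|_{L^2}+\kappa^{-1}\int|\xi|^{\frac12}P\,d\xi\le C\kappa^{-1}d^{\frac12}\le C\gamma^{\frac12}.
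\end{equation}

\smallskip
\noindent\emph{Step 1. A uniform bound.} The free evolution in \eqref{eq-h} is
\[
E(s)h_0(\xi)=h_0(\xi+s)\exp\Big(-\mu\int_0^s\big(d^2+(\xi+s')^2\big)ds'\Big).
\]
Set $\|h\|_{\mathcal Y}=\sup_{[0,S]}\|h\|_\kappa+\|Ph\|_{L^2(0,S;L^1_\xi)}$. Clearly $\|E(s)h_0\|_\kappa\le1+s$. Let $B(\xi)$ be the $L^2$ norm of $\langle\cdot/\kappa\rangle^{-1}h_0$ on $(\xi,\xi+S)$. Then $\|B\|_{L^\infty}\le1$ and $\|B\|_{L^2}\le S^{1/2}$. By Minkowski's inequality and \eqref{eq-P},
\[
\|PEh_0\|_{L^2(0,S;L^1_\xi)}\le(1+S)\int\big(P+\kappa^{-1}|\xi|P\big)B\,d\xi\le CS^{\frac32}.
\]
Consequently
\begin{equation}\label{eq-free}
\|Eh_0\|_{\mathcal Y}\le CS^{\frac32},\qquad\Big\|\int_0^sE(s-s')f(s')ds'\Big\|_{\mathcal Y}\le CS^{\frac32}\int_0^S\|f\|_\kappa\,ds.
\end{equation}
By \eqref{eq-close} and Young's inequality, $\|f\|_\kappa\le C\|Ph\|_{L^1}+C\gamma\|h\|_\kappa$. On an interval of small absolute length the Duhamel term can therefore be absorbed. Iterating over such intervals gives $\|h\|_{\mathcal Y}\le C_S$.

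\smallskip
\noindent\emph{Step 2. Reduction to the Volterra equation.} Let $\psi=\int Ph\,d\xi$ and $\psi_0=\int PEh_0\,d\xi$. We have $\Sigma_*\in H^1$ and $\min\{1,|\xi|\}\langle\xi/\kappa\rangle\le2|\xi|$. Hence, by \eqref{eq-P},
\[
\kappa^{-1}\|\Sigma_**(Ph)-\psi\Sigma_*\|_{L^2}\le C\kappa^{-1}\int\min\{1,|\xi|\}P|h|\,d\xi\le C\gamma^{\frac12}\|h\|_\kappa.
\]
Together with \eqref{eq-close} and Step 1, this gives $\int_0^S\|f-\kappa^{-1}\psi\Sigma_*\|_\kappa ds\le C_S\gamma^{1/2}$. Next, $1-e^{-x}\le x^{1/2}$ and $d/\kappa\le1$ imply
\[
\kappa^{-1}\|E(s)\Sigma_*-\Sigma_*(\cdot+s)\|_{L^2\cap L^\infty}\le C_S\mu^{\frac12}\le C_S\gamma^{\frac12},\qquad0\le s\le S.
\]
Duhamel's formula and \eqref{eq-free} now yield
\begin{equation}\label{eq-rep}
h(s)=E(s)h_0+\kappa^{-1}\int_0^s\Sigma_*(\cdot+s-s')\psi(s')ds'+O_S(\gamma^{\frac12})\quad\text{in }\mathcal Y.
\end{equation}
We integrate this against $P$. Since $|\Sigma_*(\xi+s)-\Sigma_*(s)|\le C|\xi|^{1/2}$, the bound \eqref{eq-P} gives $\psi=\psi_0+\kappa^{-1}\Sigma_*\star\psi+O_S(\gamma^{1/2})$ in $L^2(0,S)$. Therefore
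\[
\psi=\psi_0+\Gamma_\kappa\star\psi_0+O_S(\gamma^{\frac12})\quad\text{in }L^2(0,S).
\]

\smallskip
\noindent\emph{Step 3. The leading term.} Substituting into \eqref{eq-rep}, we find
\[
h(S)=E(S)h_0+\int_0^SG(S-s)\psi_0(s)ds+O_S(\gamma^{\frac12}),
\]
where
\[
G(s)=\kappa^{-1}\Sigma_*(\cdot+s)+\kappa^{-1}\int_0^s\Sigma_*(\cdot+s')\Gamma_\kappa(s-s')ds'.
\]
Lemma \ref{lem-kernel} gives $\|G(s)-\frac13\mathbf 1_\kappa e^sh_*\|_{L^2}\le Ce^{(1-5\beta)s}$, and \eqref{eq-free} gives $\|\psi_0\|_{L^2(0,S)}\le CS^{3/2}$. Thus
\[
\Big\|h(S)-\frac{\mathbf 1_\kappa}3e^Sh_*\int_0^Se^{-s}\psi_0\,ds\Big\|_\kappa\le CS^{\frac32}e^{(1-5\beta)S}+C_S\gamma^{\frac12}.
\]
This proves the lemma for $\kappa\ge2$.

For $\kappa=\sqrt2$, write $\int_0^Se^{-s}\psi_0\,ds=\int\Psi h_0\,d\xi$, where
\[
\Psi(\xi)=\int_0^Se^{-s}P(\xi-s)\exp\Big(-\mu\int_0^s\big(d^2+(\xi-s')^2\big)ds'\Big)ds.
\]
We have $0\le\Psi\le C_S\langle\xi\rangle^{-2}$. As $\gamma\to0$ with $\mu\le\gamma$, the function $\Psi$ tends almost everywhere to the restriction of $e^{-\xi}$ to $[0,S]$. By dominated convergence it does so in $L^2(\langle\xi\rangle^2d\xi)$. Finally $e^S\int_S^\infty e^{-\xi}|h_0|d\xi\le CS$. For small $\gamma$ we may therefore replace $\frac13\int_0^Se^{-s}\psi_0\,ds$ by $\Lambda_*(h_0)$, with an additional error $CS$.
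\end{proof}

\subsection{Proof of Proposition \ref{prop-step}}
For a divergence free field with a single frequency $(k,l)$,
\[
\|w\|_{L^2(\R)}^2=\kappa^{-2}\|(\kappa^2-\pa_y^2)^{-\frac12}q\|_{L^2}^2+\kappa^{-2}\|\omega\|_{L^2}^2.
\]
The first term is comparable to $\kappa^{-4}\|h\|_\kappa^2$, with constants that depend only on $\gamma$. Hence, for any $\vartheta>0$,
\[
\tn w^2=\sum_l\Big(\kappa^{-4}\|h^{k,l}\|_\kappa^2+\vartheta^2\kappa^{-2}\|\omega^{k,l}\|_{L^2}^2\Big)
\]
defines a norm on $\cH_k$ that is equivalent to the $L^2$ norm, uniformly in $k$.

Let $\phi$ be the field with frequency $(1,1)$ for which $h=h_*$ and $\omega=0$, and let $\Lambda(w)=\Lambda_*(h^{1,1})$. By \eqref{eq-mode}, $\|\phi\|_{\cG}<\infty$, $\Lambda(\phi)=1$, and $\tn\phi$, $\tn\Lambda$ are absolute constants. The function $h^{1,1}$ is $-\gamma^{-2}(d^2+\xi^2)$ times the Fourier transform of $w_2^{1,1}(\gamma\,\cdot)$, so $\Lambda$ has the stated form.

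First let $U=U^b:=(b,0,0)$. Equation \eqref{eq-Sq} gives
\[
\frac d{dt}\|\omega\|_{L^2}\le Ck\gamma^2\|\omega\|_{L^2}+C\kappa\|w_2\|_{L^2},
\]
and $\|w_2\|_{L^2}\le C_\gamma\kappa^{-2}\|h\|_\kappa$. The time interval has length $S/(k\gamma)$. If $\gamma S$ is small, Lemma \ref{lem-OS} therefore implies
\[
\kappa^{-1}\|\omega(t)\|_{L^2}\le2\kappa^{-1}\|\omega(t_0)\|_{L^2}+C_{S,\gamma}\kappa^{-2}\|h_0\|_\kappa.
\]
We take $\vartheta=1/C_{S,\gamma}$. Summing this and Lemma \ref{lem-OS} over $l$ gives \eqref{eq-step1} and \eqref{eq-step2} for $U^b$.

Now let $U$ be general, with $\delta\le1$. The quantities $|\operatorname{Im}U_1|$, $|\na U|$ and $\nu^{-1}|U_\perp|^2$ are bounded. So the solutions of \eqref{eq-lin} in $\cH_k$, for $U$ and for $U^b$, satisfy
\[
\frac d{dt}\|w\|_{L^2}^2+\nu\|\na w\|_{L^2}^2\le Ck\|w\|_{L^2}^2.
\]
Let $w$ and $w^b$ be these two solutions with the same value at $t_0$. Their difference solves \eqref{eq-lin} with the source $-(U-U^b)\cdot\na w^b-w^b\cdot\na(U-U^b)$. Its $L^2$ norm is at most $C\delta(k\|w^b\|_{L^2}+\nu\|\na w^b\|_{L^2})$. On an interval of length $S/(k\gamma)$, we obtain $\|w-w^b\|_{L^2}\le C_{S,\gamma}\delta\|w(t_0)\|_{L^2}$, uniformly in $k$ and $\nu$. For small $\delta$ this gives $\tn{w-w^b}\le\tn{w(t_0)}$, which completes the proof. \qed

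\section{Quantitative estimate for the growing mode}\label{sec-3}
In this section we find a real streak of initial size $C\nu$ that amplifies the disturbance $\phi$ by a factor $e^{c/\nu}$.

We fix $S\ge1$ such that
\begin{equation}\label{eq-S}
e^{\beta S/2}\ge8C_*^3.
\end{equation}
We then fix $\gamma\le\frac1{10}$ so small that Propositions \ref{prop-streak} and \ref{prop-step} hold, and put $T_0=S/\gamma$. We call the multiples of $T_0$ grid times. Let $T$ be the last grid time not exceeding $\gamma^3\nu^{-1}$, and let $t_m$ be the first grid time not less than $\nu^{-1}m^{-3/2}$.

We always take $n$ large first, and then $\nu$ small. Since $\nu^{-1}m^{-3/2}\ge\nu^{-5/8}$ and $2^{-3/2}<0.36$, we may assume that
\begin{equation}\label{eq-times}
t_{2m}\le0.36\,t_m,\qquad t_m\le2\nu^{-1}m^{-\frac32}<\tfrac12\gamma^3\nu^{-1}\le T
\end{equation}
at all levels. For $t\ge t_m$, the left side of \eqref{eq-small} is at most $Cm^3e^{-\sqrt m/2}\le\delta$, by \eqref{eq-decay}. Thus, if $A$ is admissible at level $m$, Proposition \ref{prop-step} applies to its streak throughout $[t_m,T]$. We write $\cS_A$ for the solution operator of \eqref{eq-lin} around this streak.

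\begin{proposition}\label{prop-growth}
If $n$ is large and $\nu$ is small in terms of $n$, there is a real vector $A$, admissible at level $n$, such that
\[
\|\bar u^A(0)-\nu R_n\|_{\cG}\le\tfrac12\nu e^{-n/2},\qquad|\Lambda(\cS_A(T,0)\phi)|\ge e^{(1-\beta)\gamma T}.
\]
\end{proposition}

\subsection{The amplitude of the growing mode}
Define the functionals $\Lambda^A_t=\Lambda\circ\cS_A(T,t)$ on $\cH_+$.

\begin{lemma}\label{lem-cone}
Let $A$ be admissible at level $m$. For grid times $t_m\le t\le t'\le T$,
\[
\tn{\Lambda^A_t}\le4C_*|\Lambda_t^A(\phi)|,\qquad|\Lambda^A_t(\phi)|\ge e^{(1-\frac\beta2)\gamma(t'-t)}|\Lambda^A_{t'}(\phi)|.
\]
For $m=N$ this holds for all grid times $0\le t\le t'\le T$.
\end{lemma}
\begin{proof}
The first inequality holds at $t=T$. Suppose that it holds at $t+T_0$, and put $a=e^S\Lambda^A_{t+T_0}(\phi)$. By \eqref{eq-step1} and \eqref{eq-S},
\[
\tn{\Lambda_t^A-a\Lambda}\le4C_*^2e^{-4\beta S}|a|\le\frac{|a|}{2C_*}.
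\]
Hence $|\Lambda^A_t(\phi)|\ge|a|/2$ and $\tn{\Lambda_t^A}\le2C_*|a|$. This gives the first inequality at $t$. Since $e^S/2\ge e^{(1-\beta/2)S}$, it also gives the second one for $t'=t+T_0$, and we iterate. For $m=N$, Proposition \ref{prop-step} applies on all of $[0,T]$.
\end{proof}

In particular $|\Lambda^A_{t_m}(\phi)|\ge|\Lambda(\phi)|=1$, and we may define
\begin{equation}\label{eq-F}
F_m(A)=\frac{\Lambda_0^A(\phi)}{\Lambda_{t_m}^A(\phi)}=\frac{\Lambda^A_{t_m}\big(\cS_A(t_m,0)\phi\big)}{\Lambda^A_{t_m}(\phi)}.
\end{equation}
This is the amplitude that the period $[0,t_m]$ passes to the growing mode. We need a lower bound for it, and we will deduce one from the following upper bound.

\begin{lemma}\label{lem-upper}
There is $C_1$, independent of $n,m,\nu$, such that $|F_m(A)|\le e^{C_1t_m}$ for every $A$ admissible at level $m$.
\end{lemma}
\begin{proof}
Let $w=\cS_A(t,0)\phi$, and let $\|\cdot\|$ denote the $L^2$ norm. By Lemma \ref{lem-cone}, $|F_m(A)|\le C\|w(t_m)\|$. Put $\chi(t)=1+m^{1/2}e^{-\nu m^2t/4}$. Proposition \ref{prop-streak} and $\nu m^4\le1$ give
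\[
|\bar u_1|+|\na U_\perp|+\nu^{-1}|U_\perp|^2\le C,\qquad|\na U_1|\le C\chi^2.
\]
The large gradient of $U_1$ does not enter the bound for the pressure. Indeed, $\pa_x=i$ on $\cH_+$ and $\na\cdot w=0$, so
\[
-\Delta p=2\na\cdot(w\cdot\na U)=2\pa_xw_2+2i\na\cdot(\bar u_1w)+2\na_\perp\cdot(w\cdot\na U_\perp).
\]
Hence $\|\na p\|\le C\|w\|$. We estimate $w_\perp=(w_2,w_3)$ and $w_1$ separately, absorbing $U_\perp\cdot\na_\perp w$ in the dissipation:
\[
\frac d{dt}\|w_\perp\|^2\le C\|w\|\|w_\perp\|,\qquad\frac d{dt}\|w_1\|^2\le C\|w\|\|w_1\|+C\chi^2\|w_\perp\|\|w_1\|.
\]
Since $\chi\ge1$ is decreasing, $M=\chi^2\|w_\perp\|^2+\|w_1\|^2$ satisfies $M'\le C\chi M$. Moreover,
\[
\int_0^{t_m}\chi\,dt\le t_m+4\nu^{-1}m^{-\frac32}\le5t_m.
\]
Thus $\|w(t_m)\|\le Cm^{1/2}e^{Ct_m}$. The prefactor can be absorbed in the exponential, because $t_m\ge m^{5/2}$.
\end{proof}

\subsection{Passing from one level to the next}
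We say that $A$ is \emph{good at level $m$} if it is real, $\sum A_r^2=1$, and
\[
|A_r|\le2^{-8(r/m-1)}\qquad\text{for }m\le r\le N.
\]
A good vector is admissible.

\begin{lemma}\label{lem-relay}
Let $n\le m<N$, let $A$ be good at level $2m$ with $F_{2m}(A)\ne0$, and let $a\ge8$. Then there is a vector $A'$, good at level $m$, such that
\[
|1-A'_m|\le4^{-a},\qquad|A_r'|\le2^{-ar/(2m)}\quad\text{for }r\ge2m,
\]
and
\begin{equation}\label{eq-relay}
C_1t_m-\log|F_m(A')|\le\frac{a+7}6\big(C_1t_m-\log|F_{2m}(A)|\big).
\end{equation}
\end{lemma}
\begin{proof}
For complex $\zeta$ with $|\zeta|\le2^7$, set
\[
A_r(\zeta)=A_r\zeta^{r/(2m)}\quad(r\ge2m),\qquad A_m(\zeta)^2=1-\sum_{r\ge2m}A_r(\zeta)^2.
\]
The exponents $r/(2m)$ are integers. We have $|A_r(\zeta)|\le2^{8-r/(2m)}$ for $r\ge2m$, and hence $|A_m(\zeta)|\le2^8$. For either choice of the square root,
\[
|A(\zeta)|_m\le2^8+2^{11}\sum_{i\ge0}8^i\,2^{-2^i}\le2^8+9\cdot2^{11}<2^{15}.
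\]
So $A(\zeta)$ is admissible at level $m$.

The numerator and the denominator in \eqref{eq-F} are holomorphic on the ball $|\cdot|_m<2^{15}$. They are also even in the coordinate $A_m$. Indeed, changing its sign conjugates the solution operator by a translation in $z$. This translation multiplies $\phi$ and $\Lambda$ by opposite phases, since both involve only the frequency $(1,1)$. Both functions are therefore holomorphic in $(A_m^2,A_{2m},\dots,A_N)$. The denominator does not vanish on admissible vectors. It follows that
\[
f(\zeta)=e^{-C_1t_m}F_m(A(\zeta))
\]
is a single valued holomorphic function on $|\zeta|\le2^7$. By Lemma \ref{lem-upper}, $|f|\le1$.

At $\zeta=1$ we have $A(1)=(0,A)$, which has the same real datum as $A$, and hence the same streak. Lemma \ref{lem-cone} at level $2m$ gives $|\Lambda^A_{t_m}(\phi)|\le|\Lambda^A_{t_{2m}}(\phi)|$. Thus
\begin{equation}\label{eq-f1}
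|f(1)|\ge e^{-C_1t_m}|F_{2m}(A)|.
\end{equation}

The map $\zeta=2^{-a-1}(\eta+\eta^{-1})$ sends the annulus $1\le|\eta|\le2^{a+7}$ into the disc $|\zeta|\le2^7$. It sends the unit circle onto $I=[-2^{-a},2^{-a}]$, and a point $\eta_1\in(1,2^{a+1})$ to $\zeta=1$. Since $|f|\le1$, Hadamard's three circles theorem gives
\[
\log|f(1)|\le\Big(1-\frac{\log\eta_1}{\log2^{a+7}}\Big)\log\max_I|f|\le\frac6{a+7}\log\max_I|f|.
\]
Let $\zeta\in I$ be a point where the maximum is attained. Then $A_m(\zeta)^2\in[1-\zeta^2,1]$, and we take $A'=A(\zeta)$ with the positive root. The last inequality and \eqref{eq-f1} give \eqref{eq-relay}. For $r\ge2m$,
\[
|A_r'|\le2^{-8(r/(2m)-1)}2^{-ar/(2m)}\le2^{-8(r/m-1)}.
\]
So $A'$ is good at level $m$ and satisfies the stated bounds.
\end{proof}

\subsection{Proof of Proposition \ref{prop-growth}}
We claim that at each level $m\ge2n$ there is a good vector $A$ with
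\begin{equation}\label{eq-ind}
-\log|F_m(A)|\le15C_1t_m.
\end{equation}
At level $N$ we take $A_N=1$, and Lemma \ref{lem-cone} gives $|F_N|\ge1$. Suppose that \eqref{eq-ind} holds at level $2m$. Lemma \ref{lem-relay} with $a=8$, together with \eqref{eq-times}, gives a good vector $A'$ at level $m$ with
\[
-\log|F_m(A')|\le\tfrac32C_1t_m+\tfrac52\cdot15C_1\cdot0.36\,t_m=15C_1t_m.
\]
This proves the claim.

In the last step, from level $2n$ to level $n$, we take $a=n$. We obtain a good vector $A$ at level $n$ with
\[
|1-A_n|\le4^{-n},\qquad|A_r|\le2^{-r/2}\quad(r\ge2n),\qquad-\log|F_n(A)|\le Cnt_n.
\]
By Lemma \ref{lem-cone} and \eqref{eq-times},
\[
\log|\Lambda_0^A(\phi)|\ge\big(1-\tfrac\beta2\big)\gamma(T-t_n)-Cnt_n\ge\big(1-\tfrac\beta2\big)\gamma T-Cn^{-\frac12}\nu^{-1}.
\]
Since $T\ge\frac12\gamma^3\nu^{-1}$, the right side is at least $(1-\beta)\gamma T$ for large $n$.

It remains to estimate the datum. We have $\|R_r\|_{\cG}\le Cr^2e^{\gamma r/2}\le Cr^2e^{r/20}$ and $2^{-r/2}e^{r/20}\le e^{-0.29r}$. Hence \eqref{eq-data} gives
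\[
\|\bar u^A(0)-\nu R_n\|_{\cG}\le C\nu n^2e^{-0.58n}+C2^{-N}.
\]
Since $N\ge\frac12\nu^{-1/4}$, this is at most $\frac12\nu e^{-n/2}$ for large $n$ and small $\nu$. \qed

\section{Nonlinear instability}\label{sec-4}
In this section we prove Theorems \ref{thm} and \ref{thm2}. Let $U=(y,0,0)+\bar u$ be the real streak given by Proposition \ref{prop-growth}. Put
\[
\lambda=(1-2\beta)\gamma,\qquad\Phi(t)=\lambda t+\int_0^{\min\{t,t_n\}}\|\na U(t')\|_{L^\infty}dt'.
\]
By Proposition \ref{prop-streak} and \eqref{eq-times}, the integral is at most $C(\nu n)^{-1}$, with $C$ independent of $n$. We fix $n_0$ so large that, for $n\ge n_0$ and small $\nu$, Proposition \ref{prop-growth} holds and
\begin{equation}\label{eq-Phi}
\Phi(T)\le\big(1-\tfrac32\beta\big)\gamma T.
\end{equation}
From now on $n\ge n_0$ is fixed, and constants may depend on it.

In the slow time $\nu t\in[0,1]$, the field $\nu^{-1}U_\perp$ solves the two-dimensional Navier--Stokes equations with unit viscosity. The function $\bar u_1$ solves the corresponding advection--diffusion equation with source $-\nu^{-1}U_2$. Their data are bounded in every $H^\sigma$, uniformly in $\nu$. The standard global estimates in two dimensions give
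\begin{equation}\label{eq-reg}
\|\bar u_1(t)\|_{H^\sigma}+\nu^{-1}\|U_\perp(t)\|_{H^\sigma}\le C_\sigma,\qquad0\le t\le T.
\end{equation}

\subsection{Growth of the wave and of its harmonics}
\begin{lemma}\label{lem-harm}
For $k\in\mathbb Z$, $j\ge\max\{2,|k|\}$, $w\in\cH_k$ and $0\le t'\le t\le T$,
\[
\|\cS_U(t,t')w\|_{L^2}\le Ce^{j(\Phi(t)-\Phi(t'))-\beta\gamma(t-t')}\|w\|_{L^2}.
\]
\end{lemma}
\begin{proof}
Since $U$ is real, the solutions of \eqref{eq-lin} satisfy
\begin{equation}\label{eq-energy}
\frac d{dt}\|w\|_{L^2}\le\|\na U\|_{L^\infty}\|w\|_{L^2}.
\end{equation}
This proves the lemma on $[0,t_n]$. On $[t_n,T]$ it is enough to prove the bound $Ce^{j(1-3\beta)\gamma(t-t')}$.

For $k\ge2$, \eqref{eq-step2} and \eqref{eq-S} show that a step of length $T_0/k$ multiplies $\tn w$ by at most $e^{(1-3\beta)S}$. On $\cH_+$, \eqref{eq-step1} shows that a step of length $T_0$ multiplies it by at most $2C_*^2e^S\le e^{2(1-3\beta)S}$. We iterate, and use \eqref{eq-energy} for the last incomplete step. The space $\cH_-$ is treated by mirror symmetry, and $k<0$ by complex conjugation.

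For $k=0$, \eqref{eq-reg} gives $\frac d{dt}\|w_\perp\|_{L^2}\le C\nu\|w_\perp\|_{L^2}$ and $\frac d{dt}\|w_1\|_{L^2}\le C\|w_\perp\|_{L^2}$. So the growth is at most $C(1+t-t')$.
\end{proof}

\begin{lemma}\label{lem-wave}
There are a grid time $T_*\in(t_n,T]$ and a solution $W\in\cH_+$ of \eqref{eq-lin} such that $W(0)$ is a multiple of $\phi$ and, with $\cE(t)=e^{\Phi(t)-\Phi(T_*)}$,
\[
\Lambda(W(T_*))=1,\qquad\|W(0)\|_{\cG}\le Ce^{-\beta\gamma T/2},\qquad\|W(t)\|_{L^2}\le C\cE(t)\quad\text{on }[0,T_*].
\]
\end{lemma}
\begin{proof}
Let $w=\cS_U(t,0)\phi$, and let $T_*$ maximize $e^{-\Phi(t)}\tn{w(t)}$ over the grid times in $[0,T]$. By Proposition \ref{prop-growth} and \eqref{eq-Phi}, the maximum is at least $C_*^{-1}e^{\beta\gamma T/2}$. By \eqref{eq-energy}, $e^{-\Phi}\tn w\le C$ on $[0,t_n]$. So $T_*\ge t_n+T_0$ for small $\nu$.

By maximality, $\tn{w(T_*-T_0)}\le e^{-(1-2\beta)S}\tn{w(T_*)}$. Hence \eqref{eq-step1} shows that $w(T_*)$ differs from a multiple of $\phi$ by a field of norm at most $C_*e^{-2\beta S}\tn{w(T_*)}$. The operator $I-\phi\Lambda$ annihilates $\phi$ and has norm at most $2C_*^2$. By \eqref{eq-S},
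\[
\tn{w(T_*)-\Lambda(w(T_*))\phi}\le\tfrac12\tn{w(T_*)}.
\]
Therefore $\tn{w(T_*)}\le2C_*|\Lambda(w(T_*))|$, and we take $W=w/\Lambda(w(T_*))$. The bound for $W(0)$ follows from the size of the maximum. The bound for $W(t)$ follows from maximality at grid times, and from \eqref{eq-energy} between them.
\end{proof}

\subsection{Proof of Theorem \ref{thm}}
The field $w^{(1)}=2\operatorname{Re}(W+\mathcal RW)$ is a real, mirror symmetric solution of \eqref{eq-lin}. For $j\ge2$, let $w^{(j)}$ solve \eqref{eq-lin} with zero datum and with the source
\[
-\sum_{i=1}^{j-1}w^{(i)}\cdot\na w^{(j-i)}.
\]
The condition $l\equiv k$ mod $2$ is preserved under products, so $w^{(j)}\in\bigoplus_{|k|\le j}\cH_k$. We claim that for all $j$ and $\sigma$, if $\nu$ is small in terms of $j$ and $\sigma$, then
\begin{equation}\label{eq-wj}
\|w^{(j)}(t)\|_{H^\sigma}\le C_{j,\sigma}\cE(t)^j,\qquad0\le t\le T_*.
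\end{equation}
For $j=1$ this follows from Lemmas \ref{lem-wave} and \ref{lem-sob}, since $W(0)$ is a multiple of the fixed smooth field $\phi$. Suppose that it holds for all indices below $j$. Then the source of $w^{(j)}$ is $O(\cE^j)$ in $H^\sigma$. Lemma \ref{lem-harm} and Duhamel's formula give $\|w^{(j)}\|_{L^2}\le C_j\cE^j$, and Lemma \ref{lem-sob} gives \eqref{eq-wj}.

Let $J\ge2$ and $c_0\in(0,1)$ be constants to be chosen. Let $u$ be the local smooth solution of \eqref{eq-NS} with
\[
u_{in}=\bar u(0)+c_0w^{(1)}(0).
\]
Write $u=\bar u+w^a+w^e$, where $w^a=\sum_{j=1}^Jc_0^jw^{(j)}$. Then $w^e(0)=0$ and
\begin{multline*}
\pa_tw^e+(U+w^a+w^e)\cdot\na w^e+w^e\cdot\na(U+w^a)+\na p-\nu\Delta w^e\\
=-\sum_{i,j\le J,\ i+j>J}c_0^{i+j}w^{(i)}\cdot\na w^{(j)}.
\end{multline*}
If $c_0$ is small in terms of $J$, then $\|w^a\|_{H^4}\le1$ on $[0,T_*]$. As long as $\|w^e\|_{H^3}\le1$, the $H^3$ energy estimate and \eqref{eq-reg} give
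\[
\frac d{dt}\|w^e\|_{H^3}\le C_2\|w^e\|_{H^3}+C_J(c_0\cE)^{J+1},
\]
where $C_2$ does not depend on $J$. We choose $J$ with $J\lambda\ge C_2$. Since $\cE'\ge\lambda\cE$, Gronwall's inequality gives $\|w^e\|_{H^3}\le\lambda^{-1}C_J(c_0\cE)^{J+1}$. For small $c_0$ this is less than $\frac12$. Hence the solution remains smooth on $[0,T_*]$, and
\begin{equation}\label{eq-final}
\|u-\bar u-c_0w^{(1)}\|_{H^3}\le Cc_0^2\cE^2\qquad\text{on }[0,T_*].
\end{equation}
The constants $J$ and $c_0$ do not depend on $\nu$, and only finitely many cases of \eqref{eq-wj} have been used.

We now check the conclusions. We have $n^{-3/2}\nu^{-1}\le t_n\le T_*\le\nu^{-1}$. The bounds for $u_{in}$ follow from Proposition \ref{prop-growth}, Lemma \ref{lem-wave} and $T\ge\frac12\gamma^3\nu^{-1}$. By \eqref{eq-final}, for small $c_0$,
\[
\|u_{\neq}(t)\|_{H^3}\le Cc_0\cE(t)\le e^{-\gamma(T_*-t)/2}.
\]
The $(1,1)$ mode of $w^{(1)}$ is that of $W$. Hence, again for small $c_0$,
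\[
\Big|\int_\R u_2^{1,1}(T_*)\varphi\,dy\Big|=|\Lambda(u(T_*))|\ge c_0-Cc_0^2\ge\frac{c_0}2.
\]
Since $\varphi\in L^2$ is fixed and $\|u_2^{1,1}(T_*)\|_{L^2}\le Cc_0$, the part of this integral outside a fixed bounded interval is at most $c_0/4$. The $L^2$ norm of $u_2^{1,1}(T_*)$ on this interval is therefore bounded below, independently of $\nu$. This gives both lower bounds for the mode $(1,1)$. Finally, $u$ is mirror symmetric by uniqueness, so $u_2^{1,-1}=u_2^{1,1}$. \qed

\subsection{Proof of Theorem \ref{thm2}}
Each of the norms $X$ satisfies $C_X^{-1}\|f\|_{H^2}\le\|f\|_X\le C_X\|f\|_{\cG}$. Fix one value of $n$ in Theorem \ref{thm}, and let $c_*\le c$. The datum of that theorem satisfies $\|u_{in}\|_X\le C\nu$, and $\|u_{\neq}(T_*)\|_{L^2}\ge c_*$. This is the upper bound. If $\|u_{in}\|_X$ is a sufficiently small multiple of $\nu$, then \eqref{eq-WZ} gives $\|u_{\neq}(t)\|_{L^2}<c_*$ for all $t$. This is the lower bound. \qed

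\appendix
\section{Sobolev estimate for the linearized equation}
In this appendix we show that, at a fixed streamwise frequency, derivatives grow no faster than the $L^2$ norm. We keep the notation of Section \ref{sec-4}.

\begin{lemma}\label{lem-sob}
Let $k\in\mathbb Z$, let $j,\sigma\ge1$ be integers, and let $\nu$ be small in terms of $k$ and $\sigma$. Suppose that $w\in\cH_k$ solves \eqref{eq-lin} with a source $f$, that $\|w(0)\|_{H^\sigma}\le\cE(0)^j$, and that $\|w\|_{L^2}+\|f\|_{H^\sigma}\le\cE^j$ on $[0,T_*]$. Then $\|w\|_{H^\sigma}\le C_{k,\sigma}\cE^j$ on $[0,T_*]$.
\end{lemma}
\begin{proof}
The constants below may depend on $k$ and $\sigma$. Put
\[
B=\|w\|_{H^{\sigma-1}}+\nu\|w\|_{H^\sigma}+\|f\|_{H^\sigma}.
\]
The pressure satisfies
\[
-\Delta p=2ik\,w\cdot\na U_1+2\na_\perp\cdot(w\cdot\na U_\perp)-\na\cdot f.
\]
By \eqref{eq-reg}, $\|\na^{\sigma+1}p\|_{L^2}\le CB$. The operator $U\cdot\na=ikU_1+U_\perp\cdot\na_\perp$ is skew-symmetric, and $\|[\na^\sigma,U\cdot\na]w\|_{L^2}\le CB$. The only term of top order without a factor $\nu$ is the lift-up term $w_\perp\cdot\na_\perp U_1$, which appears only in the equation for $w_1$. Thus
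\[
\frac d{dt}\|\na^\sigma w_\perp\|_{L^2}\le CB,\qquad\frac d{dt}\|\na^\sigma w_1\|_{L^2}\le CB+C_3\|\na^\sigma w_\perp\|_{L^2}.
\]
The quantity $M=\|\na^\sigma w_\perp\|_{L^2}+\frac\lambda{4C_3}\|\na^\sigma w_1\|_{L^2}$ satisfies $M'\le\frac\lambda4M+CB$. We interpolate $H^{\sigma-1}$ between $L^2$ and $H^\sigma$, and take $\nu$ small. This gives $M'\le\frac\lambda2M+C\cE^j$. Since $(\cE^j)'\ge\lambda\cE^j$, Gronwall's inequality yields $M\le C\cE^j$.
\end{proof}

\end{document}
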